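\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,latexsym}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\g}{\mathfrak g}
\newcommand{\uu}{\mathfrak u}
\newcommand{\jj}{\mathfrak j}
\newcommand{\EE}{\mathcal E}
\newcommand{\RR}{\mathcal R}
\newcommand{\GG}{\mathcal G}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title[$L$ Functions Represented by Global Integrals]
{\bf On the $L$ Functions Represented by Global Unipotent Integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we study the limits of the Rankin--Selberg method. We
consider integrals of generic cusp forms against Eisenstein series, of
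any length and on any split groups, which satisfy Ginzburg's dimension
equation and unfold through the open double coset to the Whittaker
model. We prove that such an integral can represent $L(s,\pi,r)$ only
if $r$ belongs to a short explicit list. In particular the known
families of adjoint, exterior cube, spin and triple product integrals
cannot be continued. We also prove that twists by $GL_3$ can occur only
for the standard representations of the classical groups, or in rank at
most three.
\end{abstract}

\maketitle \baselineskip=18pt

\section{\bf Introduction}

In this paper we ask which Langlands $L$ functions can be reached by
the Rankin--Selberg method. The method starts from an integral of cusp
forms against Eisenstein series, each possibly replaced by one of its
Fourier coefficients. One unfolds it to an integral of Whittaker
coefficients, and identifies the unramified local factors with those of
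an $L$ function $L(s,\pi,r)$. In \cite{G1} Ginzburg poses the problem
of classifying the Eulerian integrals of this kind which satisfy his
dimension equation. He lists the candidates in one family, for the
groups of integration $GL_2$ and $GL_3$, and unfolds them for $GL_2$.
What one hopes to learn from such a classification is which
representations $r$ can occur. We address this question directly, for
all split groups and for integrals of any length.

The known constructions come in families which break off abruptly.
There are integrals for the adjoint $L$ function of $GL_3$ and $GL_4$,
see \cite{G2} and \cite{B-G3}, and one is proposed for $GL_5$ in
\cite{G-H2}. The exterior cube stops at $GL_6$ \cite{G-R}. The spin $L$
functions stop at $GSp_{10}$ and $GSO_{12}$, see \cite{B-G1} and
\cite{G3}. The groups of type $E$ stop at $E_7$ \cite{G4}, and the
triple product stops at $GL_2\times GL_2\times GL_2$ \cite{Ga}.

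Our main result, Theorem \ref{th1}, is that $r$ must appear in Table 1
or Table 2. In these tables each of the above families ends exactly
where the literature ends. For example, for a cusp form on $GL_n$ with
$n\ge 3$ the tables allow, up to duality and twist, only the standard
representation, the exterior and symmetric squares, the exterior cube
for $n=6$, and the adjoint representation for $n\le 5$. For $GL_2$ they
allow no symmetric power beyond the square. Theorem \ref{th2} concerns
the twists which the converse theorem \cite{C-PS} requires. If the
integral represents the twist of $L(s,\pi,r)$ by a cusp form on $GL_k$
with $k\ge 3$, then $r$ is the standard representation of a classical
group, or its image has semisimple rank at most three. Both theorems
come from one principle: {\sl an eigenspace in $r$ of a rational
semisimple element of the dual Lie algebra, for a nonzero eigenvalue,
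is a spherical module for the centralizer of that element.}

The scope of these results is as follows. They are necessary
conditions, and we do not construct an integral for every entry of the
tables. The cusp form $\pi$ is a factor of the integrand and occurs
once, so the Langlands--Shahidi method is not constrained. In Theorems
\ref{th1} and \ref{th2} the Eisenstein series are induced from
characters and generic cusp forms. Other auxiliary representations,
such as residual ones, are covered by Theorem \ref{th3}, under a
hypothesis on the local integral. We do not treat covering groups,
which are used for the symmetric square in \cite{B-G2} and for the
symmetric cube in \cite{B-G-H}.

It has long been noticed that the representations $r$ which occur are
special from the point of view of invariant theory. Ginzburg and
Hundley \cite{G-H1} record that in all known examples the algebra of
invariants is free. Sakellaridis \cite{S} interprets many integrals in
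terms of spherical varieties. The conjectures of Ben-Zvi, Sakellaridis
and Venkatesh \cite{BZ-S-V} attach periods to multiplicity free
symplectic representations, and Mao, Wan and Zhang \cite{M-W-Z} recover
many known integrals in this way. Chen \cite{Ch} classifies
representations with spherical nilcone, and tabulates the integrals
known for them. These works explain or predict integrals. We know of no
earlier theorem which restricts $r$ for all integrals of a general
shape.

The proof is local. It uses the observation of Sakellaridis and
Venkatesh, \cite{S-V} section 9.5, that unfolding is a sequence of
partial Fourier transforms, and the compact subgroups of Rodier
\cite{R} and of M\oe glin and Waldspurger \cite{M-W}. It ends by
comparing the order of a pole along a coset with the codimension of the
coset, a count of the kind familiar from Heckman and Opdam \cite{H-O}.

Section 2 contains the definitions and the two main theorems. In
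section 3 we find the representations which can satisfy the above
principle. In section 4 we derive the principle from a bound on poles,
and in section 5 we prove that bound for integrals of matrix
coefficients. In section 6 we show that unfolding produces such an
integral. This is where the dimension equation is used. The last
section proves a lemma on unipotent integrals.

\section{\bf The Basic Setup}

Let $F$ be a number field with adele ring ${\bf A}$, and fix a
nontrivial character $\psi$ of $F\backslash{\bf A}$. Reductive groups
are connected and split. Let $G_1$ and $G_2$ be reductive groups, and
let $G$ be a reductive subgroup of $G_1\times G_2$ whose projection to
$G_1$ is an embedding. We write $x=(x_1,x_2)$ for elements of the
product.

We first describe the Fourier coefficients. Let $\g=\bigoplus\g(j)$ be
the Lie algebra of $G_1\times G_2$, graded by a cocharacter. Let $\ell$
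be a linear form on $\g$ which vanishes on $\g(j)$ for $j\ne2$. We
assume that
\begin{equation}\label{good}
\text{if $j\ge1$ and $0\ne X\in\g(j)$, then
$\ell([X,\g(2-j)])\ne0$.}
\end{equation}
The $\mathfrak{sl}_2$ triple of any unipotent orbit provides such a
pair. Choose a Lagrangian $\mathfrak l\subset\g(1)$ for the form
$\ell([X,Y])$, compatible with the two factors. Put
$\uu=\mathfrak l\oplus\bigoplus_{j\ge2}\g(j)$ and
$U=\exp\uu=U_1\times U_2$. We assume that $G$ preserves the grading,
$\ell$ and $\mathfrak l$. Then $\psi_H(ug)=\psi(\ell(\log u))$ is a
character of $H=UG$.

Next, let $P$ be a parabolic subgroup of $G_2$. Let $M=P/P_0$ be a
reductive quotient, possibly trivial, with $P_0$ connected, and write
$\bar p$ for the image of $p$. Let $\mathfrak a$ be the complex span of
a set of rational characters of $P$ which includes a strictly dominant
one. For $s\in\mathfrak a$ put $\chi_s=|\cdot|^s$. Let $\pi$ and $\tau$
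be generic cuspidal representations of $G_1({\bf A})$ and $M({\bf A})$,
and let $E_\tau(\cdot,s)$ be the Eisenstein series attached to the
unnormalized induction $Ind_P^{G_2}\tau\chi_s$. We study
\begin{equation}\label{global}
\int\limits_{G(F)\backslash G({\bf A})}\
\int\limits_{U(F)\backslash U({\bf A})}
\varphi_\pi(u_1g_1)\,E_\tau(u_2g_2,s)\,\psi_H(u)\,du\,dg .
\end{equation}
Since $G_1$ and $G_2$ may be products, any number of cusp forms and of
Eisenstein series is allowed. When one integrates modulo a central
torus, as in \cite{G1}, we take trivial central characters and divide
the groups by that torus. Let $N$ be a maximal unipotent subgroup of
$\GG=G_1\times M$. The dimension equation of \cite{G1} reads
\begin{equation}\label{dim}
\dim N+\dim P\backslash G_2=\dim G+\dim U .
\end{equation}

We now say precisely what we mean by unfolding. In the next definition
all groups are defined over $F$, and a character is $\psi$ composed
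with a homomorphism to the additive group.

\begin{definition}\label{def1}
An unfolding of \eqref{global} consists of the following steps.

{\bf 1)} Choose $\eta\in G_2(F)$ such that the $H$ orbit of $P\eta$ is
open in $P\backslash G_2$, and let $S\subset H$ be its stabilizer. Map
$S$ to $\GG$ by $x\mapsto(x_1,\overline{\eta x_2\eta^{-1}})$. We
require that $\psi_H$ be trivial on the kernel, since otherwise this
double coset contributes zero. Let $S_0$ be the image, and $\xi_0$ its
character induced by $\psi_H^{-1}$.

{\bf 2)} Given $(S_i,\xi_i)$, choose a unipotent group $V_i\subset\GG$
normalized by $S_i$, with $[V_i,V_i]\subset S_i$. Let $\Xi_i$ be the
affine space of characters of $V_i$ which agree with $\xi_i$ on
$V_i\cap S_i$. Choose $\xi\in\Xi_i(F)$, with stabilizer $S_i^\xi$ in
$S_i$. Put $S_{i+1}=S_i^\xi V_i$, and let $\xi_{i+1}$ equal $\xi_i$ on
$S_i^\xi$ and $\xi$ on $V_i$.

{\bf 3)} After finitely many steps, $S_n$ is a maximal unipotent
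subgroup $N$ of $\GG$, possibly times a finite central group, and
$\xi_n$ is generic.
\end{definition}

Step {\bf 1)} unfolds the Eisenstein series. Step {\bf 2)} is a Fourier
expansion in which one orbit of characters is kept. Root exchange is a
special case, and conjugations by rational elements can be postponed to
the end. We shall not need to know why the other orbits contribute
zero.

Let $v$ be a finite place, outside a finite set which depends on these
data. In local statements a group stands for its $F_v$ points. We write
$\mathfrak o$, $\varpi$ and $q$ for the integers, a uniformizer and the
size of the residue field. We write $K_G,K_1,K_2,K_M$ for the groups of
integral points, each of volume one. If $\phi$ is a right
$K_1\times K_M$ invariant function on $\GG$, define $\phi_s$ on
$G_1\times G_2$ by $\phi_s(g_1,pk)=\chi_s(p)\phi(g_1,\bar p)$, where
$p\in P$ and $k\in K_2$. We use the same notation for functions on $M$.
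The unramified local factor of the unfolded integral is
\begin{equation}\label{local}
\ZZ(W)=\int\limits_{S\backslash H}(\iota W)_s(x_1,\eta x_2)\,
\psi_H(x)\,dx,\qquad
\iota_i\phi(g)=\int\limits_{S_i^\xi\backslash S_i}
\phi(\sigma g)\,\xi_i(\sigma)^{-1}d\sigma .
\end{equation}
Here $\iota=\iota_0\iota_1\cdots\iota_{n-1}$, and $W$ is an unramified
Whittaker function on $\GG$. As usual, each local $\xi_i$ is multiplied
by the character, trivial on unipotent elements, which makes the
integrands into densities on the quotients.

Let $\check G$ be the dual group of $G_1$, with maximal torus
$\check T$, and let $\check T_c$ be the maximal compact subgroup of
$\check T$. Let $W_{t,y}$ be the normalized unramified Whittaker
function with unitary Satake parameters $t\in\check T_c$ for $G_1$ and
$y$ for $M$.

\begin{definition}\label{def2}
Let $r$ be an irreducible representation of $\check G$. We say that $r$
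occurs in \eqref{global} if there is an unfolding with the following
property at almost all $v$. For $s$ in a nonempty open subset of the
domain of absolute convergence of the Eisenstein series, and for all
$t,y$, the multiple integral \eqref{local} converges absolutely and
\begin{equation}\label{euler}
\ZZ(W_{t,y})=c(y,s)\prod_{i=1}^m\det(1-z_i\,r_i(t))^{-1},\qquad
z_i=y^{\beta_i}q^{-a_i(s)} .
\end{equation}
Here the $r_i$ are representations of $\check G$ with $r_1=r$, the
$\beta_i$ are weights, the $a_i$ are nonconstant affine functions, and
$c$ is continuous and not identically zero.
\end{definition}

This allows any product of $L$ functions
$L(a(s),\pi\times\tau,r\otimes r')$, in one or several variables,
divided by any normalizing factor which does not involve $\pi$.

As an example, let $G=G_2=PGL_2$, let $G_1=PGL_2\times PGL_2$, let $P$
be the Borel subgroup, and let $U$ and $M$ be trivial. Then $S_0$ is
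the diagonal Borel subgroup of $G_1$. One expansion, with $V_0=N$,
completes the unfolding, and \eqref{local} is the classical local
integral for $GL_2\times GL_2$.

We name an irreducible representation by the image of the derived group
of $\check G$, and its rank is the rank of this image. A group alone
stands for its defining or smallest representation, and $Spin_n$ for a
spin or half spin representation. A subscript zero denotes the
primitive part.

\begin{theorem}\label{th1}
Suppose that \eqref{global} satisfies the dimension equation
\eqref{dim}. Then every irreducible representation $r$ with $\dim r>1$
which occurs in it appears in Table 1 or in Table 2.
\end{theorem}

\begin{theorem}\label{th2}
Suppose in addition that $M$ is $GL_k$ or $PGL_k$ with $k\ge3$, and
that the product \eqref{euler} includes the local factor of
$L(a(s),\pi\times\tau,r\otimes St)$. Then $r$ is $SL_n$, $Sp_{2n}$ or
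$SO_n$, or else its rank is at most three.
\end{theorem}

\section{\bf The Relevant Representations}

The complexity of a module for a complex reductive group is the
smallest codimension of an orbit of a Borel subgroup. The module is
spherical if its complexity is zero. A submodule of a spherical module
is spherical. By Kac's classification \cite{K}, an irreducible
spherical module of dimension greater than one appears in Table 1.

\begin{table}[ht]
\begin{center}\begin{tabular}{|l|l|}
\hline one factor & $SL_n$,\ \ $Sp_{2n}$,\ \ $SO_n$,\ \ $S^2SL_n$,\ \
$\Lambda^2SL_n$,\\
& $Spin_7$,\ \ $Spin_9$,\ \ $Spin_{10}$,\ \ ${\rm G}_2$,\ \ $E_6$\\
\hline two factors & $SL_m\otimes SL_n$,\ \ $SL_2\otimes Sp_{2n}$,\ \
$SL_3\otimes Sp_{2n}$,\ \ $SL_n\otimes Sp_4$\\ \hline
\end{tabular}
\bigskip\caption{}
\end{center}
\end{table}

\begin{table}[ht]
\begin{center}\begin{tabular}{|l|l|}
\hline one factor & $\Ad SL_n$ and $\Lambda^2_0Sp_{2n}$ for
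$n=3,4,5$;\ \ $\Ad Sp_4$,\\
& $\Lambda^3SL_6$,\ \ $\Lambda^3_0Sp_6$,\ \ $Spin_{11}$,\ \
$Spin_{12}$,\ \ $F_4$,\ \ $E_7$\\
\hline two factors & $SL_2\otimes SO_n$,\ \ $SL_2\otimes Spin_7$,\ \
$SL_2\otimes {\rm G}_2$,\ \ $SO_3\otimes SO_3$,\\
& $SL_4\otimes Sp_{2n}$,\ \ $Sp_4\otimes Sp_{2n}$,\ \
$Sp_6\otimes Sp_6$\\
\hline three factors & $SL_2\otimes SL_2\otimes SL_2$\\ \hline
\end{tabular}
\bigskip\caption{}
\end{center}
\end{table}

\begin{proposition}\label{prop1}
Let $r$ be an irreducible representation of $\check G$ with
$\dim r>1$. Assume that for every rational cocharacter $x$ of
$\check T$, the eigenspace of $x$ in $r$ for the eigenvalue one is a
spherical module for the centralizer of $x$. Assume also that the
nonzero weights of $r$ are primitive in $X^*(\check T)$. Then $r$
appears in Table 1 or in Table 2.
\end{proposition}

\begin{proof}
If the connected center acts nontrivially, take $x$ central. Then $r$
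is spherical. So we may assume that $\check G$ is semisimple, and that
each simple factor acts nontrivially. By scaling $x$, the hypothesis
applies to every nonzero eigenvalue.

Write the highest weight as $\lambda=\sum a_i\omega_i$, in the
numbering of Bourbaki, and call the node $i$ labelled if $a_i>0$. Let
$x_i$ be the fundamental coweight, and $\mathfrak n_i$ its eigenspace
for the eigenvalue $-1$ in the Lie algebra. We use two rules.

{\bf A)} Deleting any node from the labelled diagram leaves the trivial
representation or an entry of Table 1. Indeed, what is left is the
eigenspace $E_i$ of $x_i$ for its largest eigenvalue $\lambda(x_i)>0$.

{\bf B)} If $a_i>0$ and $\lambda(x_i)\ne1$, then
$E_i\otimes\mathfrak n_i$ is spherical. Indeed, $r$ is the quotient of
the generalized Verma module of $E_i$ by a submodule generated at depth
$a_i+1\ge2$. Hence $E_i\otimes\mathfrak n_i$ is the eigenspace for the
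eigenvalue $\lambda(x_i)-1$.

From a simple factor of rank at least two we can always delete a node
and keep a label. So if there are at least three factors, rule {\bf A)}
shows that there are exactly three, all of rank one, and then that
$r=SL_2\otimes SL_2\otimes SL_2$.

Suppose that $r=r'\otimes r''$ has two factors. By {\bf A)} both are in
Table 1. If both have rank one, each is $SL_2$ or $SO_3$. Suppose that
$r'$ has rank at least two. By {\bf A)}, the representation $r''$ is
some $SL_n$ or $Sp_{2n}$, and so is every nontrivial representation
obtained from $r'$ by deleting a node. This leaves
$r'=SL_n,Sp_{2n},SO_n,Spin_7$ or ${\rm G}_2$, and settles the case
$r''=SL_2$. If $r''$ also has rank at least two, both factors are of
the form $SL_n$ or $Sp_{2n}$. For $SL_m\otimes Sp_{2n}$ we need
$SL_{m-1}\otimes Sp_{2n}$ in Table 1, so $n=2$ or $m\le4$. For
$Sp_{2m}\otimes Sp_{2n}$ with $m\le n$ we need $Sp_{2m}\otimes SL_n$ in
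Table 1, so $m=2$ or $m=n=3$.

Now let $\check G$ be simple. In rank one, primitivity excludes
$S^kSL_2$ for $k\ge3$. In rank two, a spherical eigenspace of $x_i$ has
dimension at most three. If both nodes are labelled then
$\dim E_i\otimes\mathfrak n_i\ge4$. So $\lambda(x_i)=1$ for both $i$,
which forces $r=\Ad SL_3$. A single label is at most two by {\bf A)}.
It is not on the long node of ${\rm G}_2$, where
$\dim\mathfrak n_i=4$. Primitivity excludes $S^2_0SO_5$ and the $27$
dimensional representation of ${\rm G}_2$. What remains is in the
tables. In rank at least three there are three cases.

{\bf 1)} {\sl At least two nodes are labelled.} By {\bf A)}, given any
two labelled nodes, the diagram has no other end. So it is a path, and
$\lambda=a\omega_1+b\omega_n$. Unless $r$ is the adjoint representation
in type $A$, we have $\lambda(x_1)>1$. Then $E_1\otimes\mathfrak n_1$
has a constituent labelled at the nodes $2$ and $n$ of a connected
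diagram, which contradicts {\bf B)}. For $\Ad SL_n$ with $n\ge6$, take
$x=(3,2,2,1,1,0,\ldots)$ modulo the center. Here and below the dots are
rational numbers in general position. The eigenspace has dimension
$2+4+2=8$, and the Borel subgroup of the centralizer acts on it through
a group of dimension $7$. Hence $n\le5$.

{\bf 2)} {\sl $\lambda=a\omega_i$ with $a\ge2$.} By {\bf A)} we have
$a=2$, and deleting any other node leaves $i$ at an end of a component
of type $A$. So $\lambda$ is twice the highest weight of $SL_n$, $SO_n$
or $Sp_{2n}$. In the last two cases take
$x=(\frac32,\frac12,\frac12,\ldots)$. The eigenspace has the five
weights $2e_2,\ e_2+e_3,\ 2e_3,\ e_1-e_2,\ e_1-e_3$, and the Borel
subgroup acts through a group of dimension $4$. So $r=S^2SL_n$.

{\bf 3)} {\sl $\lambda=\omega_i$.} In type $A$, deleting either end
leaves only the possibilities $SL_n$, $\Lambda^2SL_n$ and
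$\Lambda^3SL_6$. In types $B,C,D$, deleting the first node shows that
$i\le2$, or $r=Spin_m$ with $m\le12$, or $r=\Lambda^3_0Sp_6$. For
$\Lambda^2SO_m$ with $m\ge7$ we have $\lambda(x_2)=2$ and
$\mathfrak n_2=SL_2\otimes SO_{m-4}$, which contradicts {\bf B)}. For
$\Lambda^2_0Sp_{2n}$ with $n\ge6$ take $x=(2,1,1,1,0,0,\ldots)$. The
eigenspace has dimension $3+12=15$, while the Borel subgroup of
$GL_1\times GL_3\times Sp_4$ has dimension $13$.

In the exceptional types $\omega_i(x_i)>1$ for all $i$, so
$\mathfrak n_i$ must be in Table 1. Its labels sit at the neighbours of
$i$. This leaves $i=1,6$ for $E_6$, and $i=7$ for $E_7$, nothing for
$E_8$, and $i=3,4$ for $F_4$. For $F_4$ and $i=3$, deleting the first
node gives $\Lambda^2_0Sp_6$, which contradicts {\bf A)}.
\end{proof}

\section{\bf On Some Rational Functions}

Fix a subgroup $\Gamma\subset{\bf C}^*$ which contains $q^{1/2}$. A
subset of a lattice $Y$ is polyhedral if it is defined by finitely many
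integral linear inequalities. Let $\EE_\kappa(Y)$ be the span of the
functions ${\bf 1}_C\,p\,\chi$, where $C$ is polyhedral, $p$ is a
polynomial of degree at most $\kappa$, and $\chi:Y\to\Gamma$ is a
homomorphism. These spaces are preserved by multiplication by $\EE_0$,
by pullback under affine maps, and by extension by zero from a direct
summand.

Put $X=X^*(\check T)$. Let $\RR_\kappa$ be the
${\bf C}[\check T]$ module spanned by the functions
\begin{equation}\label{frac}
\prod_{i=1}^j(1-c_it^{\lambda_i})^{-m_i},
\end{equation}
where the $\lambda_i\in X$ are primitive and linearly independent,
$c_i\in\Gamma$, $m_i\ge1$ and $\sum(m_i-1)\le\kappa$. It is stable
under the Weyl group.

\begin{lemma}\label{lem1}
If $a\in\EE_\kappa(X)$ tends to zero at infinity, then
$\sum_\nu a(\nu)t^\nu$ converges absolutely on $\check T_c$ to an
element of $\RR_\kappa$.
\end{lemma}

\begin{proof}
Cut $X$ into finitely many polyhedral sets $C$, each inside an orthant,
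on each of which $a=\sum p_\chi\chi$. We claim that $C$ is a finite
disjoint union of sets $\nu+{\bf N}\lambda_1+\cdots+{\bf N}\lambda_j$
with the $\lambda_i$ primitive and independent. If $C$ is infinite,
choose a primitive $\lambda$ with $C+\lambda\subset C$. Then $C$ is the
disjoint union of the rays $\nu+{\bf N}\lambda$, for $\nu$ in
$C'=C\setminus(C+\lambda)$. The set $C'$ is a finite disjoint union of
polyhedral sets, on each of which some defining form $l$ of $C$ with
$l(\lambda)\ne0$ is constant. The claim follows by induction on the
dimension of the affine span.

On one such set, write $a=\sum p_\chi\chi$ with distinct characters
$\chi$ of ${\bf N}^j$ and nonzero $p_\chi$. Each $\chi$ is a linear
combination of shifts of $a$, so it tends to zero, and
$|\chi(\lambda_i)|<1$. Expand $p_\chi$ in the products
$\prod\binom{n_i+m_i-1}{m_i-1}$ with $\sum(m_i-1)\le\kappa$, and sum.
\end{proof}

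With $\alpha$ running over the roots of $\check G$, put
$$D(t)=\prod_\alpha(1-q^{-1}t^\alpha),\qquad
\Delta(t)=\prod_{\alpha>0}(1-t^\alpha).$$

\begin{proposition}\label{prop2}
Let $Z(t)=\prod_{i=1}^m\det(1-z_ir_i(t))^{-1}$ with $z_i\in{\bf C}^*$.
Assume that $ZD\Delta\in\RR_\kappa$, and that $q,z_1,\ldots,z_d$ are
multiplicatively independent, where $1\le d\le m$.

{\bf a)} Let $x_1,\ldots,x_d$ be rational cocharacters of $\check T$,
with common centralizer $L$. Then the $L$ module
$$E=\bigoplus_{i=1}^d\{w\in r_i\ :\ x_jw=\delta_{ij}w\ \text{for all}\
j\}$$ has complexity at most $\kappa$.

{\bf b)} If $\Gamma$ is torsion free, then the nonzero weights of $r_1$
are primitive.
\end{proposition}

\begin{proof}
{\bf a)} Let $c$ be the complexity. We use the local structure theorem
of \cite{B-L-V}, in the form of \cite{T} Theorem 4.7. It gives a
standard parabolic subgroup $L'Q_u$ of $L$, and a locally closed $L'$
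stable subvariety $Y\subset E$ on which $[L',L']$ acts trivially, such
that $Q_u\times Y\to E$ is an open embedding. Let $A$ be the identity
component of the kernel of $\check T$ on $Y$, and put
$k=\dim\check T/A$. Then $c=\dim Y-k$. Let $b$ be the number of
positive roots of $L$ which are trivial on $A$. None of them is a root
of $L'$, since $A$ contains the coroots of $L'$. The variety
$Q_u^A\times Y$ is open in the vector space $E^A$. Hence
\begin{equation}\label{count}
\dim E^A=b+k+c .
\end{equation}

Put $t_0=\exp(-\sum_j(\log z_j)x_j)$, and let $t$ be a general point of
the coset $t_0A$. The order of a rational function at $t$ is the
multiplicity at $t$ of its numerator minus that of its denominator.
This is a valuation. If $t^\alpha\in\{1,q\}$, then $\alpha$ is trivial
on $A$ and $t^\alpha=t_0^\alpha$. By independence $\alpha(x_j)=0$ for
all $j$, so $\alpha$ is a root of $L$ and $t^\alpha=1$. Thus $D$ has
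order zero and $\Delta$ has order $b$. Each weight of $E^A$ gives a
factor of $Z^{-1}$ which vanishes at $t$. By \eqref{count} the order of
$ZD\Delta$ is at most $-k-c$.

On the other hand, a factor $1-c_it^{\lambda_i}$ in \eqref{frac} can
vanish at $t$ only if $\lambda_i$ is trivial on $A$. At most $k$ of the
independent $\lambda_i$ have this property. So the order of $ZD\Delta$
is at least $-k-\kappa$, and $c\le\kappa$.

{\bf b)} Let $n\lambda$ be a weight of $r_1$, with $\lambda$ primitive
and $n\ge1$. Then $Z$ has a pole along each of the $n$ irreducible
divisors $t^\lambda=\gamma$, where $\gamma^nz_1=1$. By independence,
$D\Delta$ does not vanish along them. The polar divisors of
\eqref{frac} are the $t^{\lambda_i}=c_i^{-1}$, so each $\gamma$ lies in
$\Gamma$. Then $\Gamma$ contains the $n$-th roots of unity, and $n=1$.
\end{proof}

\section{\bf On Some Local Integrals}

This section is local, and does not use the dimension equation. Let $T$
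be a split maximal torus of $G$, and $T_i$ a split maximal torus of
$G_i$ which contains its image. Then $X=X_*(T_1)$. Since $G$ embeds in
$G_1$, the lattice $X_*(T)$ is a direct summand of $X$.

Let $\Theta$ be a subquotient of the normalized principal series of
$G_2$ attached to an unramified character $e$ of $T_2$. Let $\Gamma$ be
generated by $q^{1/2}$ and the values of $e$. For a standard Levi
subgroup $M'$, the elements $\varpi^\lambda$ of the connected center of
$M'$ act on the corresponding Jacquet module of $\Theta$. This module
has finite length, so the matrix coefficients of the action have the
form $\sum p_\chi(\lambda)\chi(\lambda)$, with $\chi$ valued in
$\Gamma$ and $\deg p_\chi$ bounded. Let $\kappa(\Theta)$ be the largest
degree which occurs for any $M'$.

\begin{lemma}\label{lem2}
For every matrix coefficient $b$ of $\Theta$, the function
$\lambda\mapsto b(\varpi^\lambda)$ lies in
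$\EE_{\kappa(\Theta)}(X_*(T_2))$. If $e$ has trivial stabilizer in the
Weyl group, then $\kappa(\Theta)=0$.
\end{lemma}

\begin{proof}
It is enough to consider dominant $\lambda$. By \cite{Ca} Theorem
4.3.3, there is a constant $C$ with the following property. If $M'$ is
defined by the simple roots with $\langle\alpha,\lambda\rangle<C$, then
$b(\varpi^\lambda)$ is the corresponding matrix coefficient of the
Jacquet module for $M'$. Fix $M'$ and the values
$\langle\alpha,\lambda\rangle$ for these roots. This cuts the chamber
into finitely many polyhedral sets, each inside a coset of the
cocharacter lattice of the connected center of $M'$. The first
assertion follows.

If the stabilizer is trivial, the Jacquet module for the Borel subgroup
is a sum of distinct characters. So it is killed by
$f(\varpi^\lambda)$, for a polynomial $f$ with simple roots. If
$\varpi^\lambda$ is central in $M'$, the image of $f(\varpi^\lambda)$
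in the Jacquet module for $M'$ is a submodule whose Borel Jacquet
module is zero. No irreducible subquotient of a principal series has
this property, so the image is zero. Hence the action is semisimple.
\end{proof}

For $g\in G_1$ let $\inv(g)$ be the dominant $\nu\in X$ with
$g\in K_1\varpi^\nu K_1$.

\begin{lemma}\label{lem3}
Fix $g,g'\in G_1$. Then $X$ is a finite disjoint union of polyhedral
sets, on each of which $\inv(g\varpi^\lambda g')=w\lambda+\nu_0$ for a
fixed Weyl element $w$ and a fixed $\nu_0\in X$.
\end{lemma}

\begin{proof}
After changing $g$ and $g'$ by Weyl elements we may take $\lambda$
dominant. Let $\sigma$ be an irreducible algebraic representation of
$G_1$ with lowest weight $\omega$, normed by a $K_1$ stable lattice
which is the sum of its weight spaces. Then
$\|\sigma(x)\|=q^{-\langle\omega,\inv(x)\rangle}$. The operator
$B_\lambda=\varpi^{-\langle\omega,\lambda\rangle}\sigma(\varpi^\lambda)$
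has norm one. So $\|\sigma(g)B_\lambda\sigma(g')\|$ is bounded below,
and for $C$ large it depends only on $B_\lambda$ modulo $\varpi^C$.
Thus $\langle\omega,\inv(g\varpi^\lambda g')-\lambda\rangle$ depends
only on the numbers $\min(\langle\alpha,\lambda\rangle,C)$, for the
simple roots $\alpha$ of $G_1$. Apply this to finitely many $\omega$
which span $X^*(T_1)\otimes{\bf Q}$.
\end{proof}

For $a\in T$ put $d(a)=\prod_\beta\max(1,|\beta(a)|)$, the product
being over the weights of $T$ in $\uu$ with multiplicity. The next
lemma is proved in section 7. Its point is the uniformity in $a$.

\begin{lemma}\label{lem4}
There are compact open subgroups $U(n)$, defined for $n$ large, which
increase to $U$ and have the following property. Let $K_0$ be a compact
open subgroup of $G_1\times G_2$. For $n$ sufficiently large, all
$m\ge n$, all $a\in T$ and all bi-$K_0$-invariant functions $\Phi$, we
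have
$$\int\limits_{U(m)aU(m)a^{-1}}\Phi(ua)\psi_H(u)\,du=
\frac{d(a)}{\vol U(n)}\int\limits_{U(n)\times U(n)}
\Phi(uau')\psi_H(uu')\,du\,du' .$$
\end{lemma}

Let $\Phi$ be bi-invariant under a compact open subgroup, and assume
that its support has bounded projection to $G_1$. Let $\Phi^\natural$
be its average over $K_G$ on both sides. Define
$$\int_H^*\Phi\,\psi_H=\sum_{\lambda}\vol(K_G\varpi^\lambda K_G)
\lim_{m\to\infty}\int\limits_{U(m)\varpi^\lambda U(m)\varpi^{-\lambda}}
\Phi^\natural(u\varpi^\lambda)\psi_H(u)\,du,$$ where $\lambda$ runs
over the dominant elements of $X_*(T)$. The sum is finite. If $\Phi$ is
integrable on $H$, this is its integral against $\psi_H$ for the right
Haar measure $du\,dg$. Take $K_0$ normal in $K_1\times K_2$. Lemma
\ref{lem4} gives a function $v\in\EE_0(X_*(T))$, and finitely many
constants $c_i$ and elements $g_i,g_i'$ of $G_1\times G_2$, such that
\begin{equation}\label{finite}
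\int_H^*\Phi\,\psi_H=\sum_{\lambda\in X_*(T)}v(\lambda)\sum_ic_i\,
\Phi(g_i\varpi^\lambda g_i')
\end{equation}
for all such $\Phi$ which are bi-$K_0$-invariant.

Let $dt$ be the Sato--Tate probability measure on $\check T_c$, and
$W_t$ the normalized unramified Whittaker function of $G_1$. For $h$ in
the spherical Hecke algebra of $G_1$, define $\hat h$ by
$W_t*h=\hat h(t)W_t$.

\begin{definition}\label{def3}
A continuous Weyl invariant function $Z$ on $\check T_c$ is attached to
$\Theta$ if there are finitely many $\phi_j\in C_c^\infty(G_1)$, and
matrix coefficients $b_j$ of $\Theta$, such that for all spherical $h$
\begin{equation}\label{plan}
\int_{\check T_c}\hat h(t)Z(t)\,dt=
\sum_j\int_H^*\big((\phi_j*h)\otimes b_j\big)\,\psi_H .
\end{equation}
\end{definition}

When $\phi_j$ and $b_j$ are the normalized spherical data, this says
that $Z(t)dt$ is the unramified Plancherel measure of the model. That
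is how $L$ functions enter in \cite{S-V} and \cite{BZ-S-V}.

\begin{theorem}\label{th3}
Let $Z(t)=\prod_i\det(1-z_ir_i(t))^{-1}$ have no pole on $\check T_c$.
Assume one of the following.

{\bf 1)} The function $Z$ is attached to $\Theta$.

{\bf 2)} We have $G=G_1$, and
$Z(t)=\int_{N_1\backslash G_1}W_t(g)\,l(\Theta(g)w)\,dg$, absolutely
convergent on $\check T_c$. Here $N_1$ is the maximal unipotent
subgroup of $G_1$, the vector $w$ is spherical, and $l$ is a linear
form which transforms by a character under a maximal unipotent subgroup
of $G_2$ normalized by $T_2$.

Then $ZD\Delta\in\RR_{\kappa(\Theta)}$. Hence Proposition \ref{prop2}
applies, with $\kappa=\kappa(\Theta)$.
\end{theorem}

\begin{proof}
{\bf 1)} For dominant $\nu\in X$, let $h_\nu$ be the characteristic
function of $K_1\varpi^\nu K_1$. Let $m(\nu)$ be the value of
\eqref{plan} at $h_\nu$, and put $m(\nu)=0$ for other $\nu$. The
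functions $(\phi_j*h)\otimes b_j$ are bi-invariant under a group $K_0$
which does not depend on $h$. Also, $\phi_j*h$ is a fixed linear
combination of left translates of $h$. By \eqref{finite} and Lemma
\ref{lem2}, the number $m(\nu)$ is a fixed finite sum of expressions
$$\sum_{\lambda\in X_*(T)}f(\lambda)\,h_\nu(g\varpi^\lambda g'),\qquad
f\in\EE_\kappa(X_*(T)),\quad g,g'\in G_1 .$$ Extend $f$ by zero to $X$,
and apply Lemma \ref{lem3}. We obtain $m\in\EE_\kappa(X)$.

We recall Macdonald's formulas \cite{M}. Let $\rho$ be half the sum of
the positive roots of $G_1$. Let $n_\nu$ be the Poincar\'e polynomial
of the stabilizer of $\nu$, evaluated at $q^{-1}$. Put
$$C(t)=\prod_{\alpha>0}\frac{1-q^{-1}t^{-\alpha}}{1-t^{-\alpha}},\qquad
P_\nu(t)=n_\nu^{-1}\sum_w(wt)^\nu\,C(wt).$$ Then
$\hat h_\nu=q^{\langle\rho,\nu\rangle}\overline{P_\nu}$ on
$\check T_c$. The $P_\nu$ form an orthogonal basis of the invariant
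functions for the measure $D(t)^{-1}dt$, and $\|P_\nu\|^2=n_\nu^{-1}$.
Put
$$a(\nu)=q^{-\langle\rho,\nu\rangle}m(\nu).$$ Then
$a\in\EE_\kappa(X)$, and $a(\nu)=\int Z\,\overline{P_\nu}\,dt$ for
dominant $\nu$. The number $n_\nu a(\nu)$ is the $\nu$-th Fourier
coefficient of the smooth function
$Z\prod_{\alpha>0}(1-q^{-1}t^\alpha)(1-t^{-\alpha})$, so $a$ tends to
zero. By Lemma \ref{lem1}, the sum $A(t)=\sum a(\nu)t^\nu$ lies in
$\RR_\kappa$. Expanding $ZD$ in the basis $P_\nu$ gives
$$Z(t)D(t)=\sum_\nu a(\nu)\,n_\nu P_\nu(t)=\sum_wA(wt)\,C(wt).$$ Since
$\Delta(t)C(wt)\in{\bf C}[\check T]$, the assertion follows.

{\bf 2)} We claim that $\lambda\mapsto l(\Theta(\varpi^\lambda)w)$ lies
in $\EE_\kappa(X_*(T_2))$. Passing to a Jacquet module, which does not
increase $\kappa$, we may assume that the character is generic. Then
the function is supported on a translate of the dominant cone. After
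translating $w$, we may assume that it is supported on the cone itself.
Let $K_0$ be a small principal congruence subgroup. By its Iwahori
factorization, for dominant $\lambda$ we may replace $l$ by its average
over $K_0$. The claim now follows from Lemma \ref{lem2}.

By the Casselman--Shalika formula \cite{C-S},
$Z=\sum a(\nu)\,\text{ch}_\nu$, where $\text{ch}_\nu$ is the
irreducible character and $a\in\EE_\kappa(X)$. Taking $t=1$ shows that
$a$ is summable. Lemma \ref{lem1} and Weyl's character formula give
$Z\Delta\in\RR_\kappa$.
\end{proof}

Case {\bf 2)} applies, for instance, to the integral of \cite{G-H3},
which uses a residual representation. The term $\kappa(\Theta)$ cannot
be dropped. If one inserts the principal series with trivial parameter
in the $GL_3\times GL_3$ integral, one obtains $L(s,\pi)^3$, and three
copies of the standard module of $GL_2$ do not form a spherical module.

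\section{\bf Unfolding Global Integrals}

We fix an unfolding of \eqref{global}, and assume the dimension
equation \eqref{dim}.

\begin{lemma}\label{lem5}
The map $S\to S_0$ is an isomorphism, and at each step the $S_i$ orbit
of $\xi$ is open in $\Xi_i$.
\end{lemma}

\begin{proof}
Let $\mathfrak q$ and $\mathfrak q_0$ be the Lie algebras of
$\eta^{-1}P\eta$ and $\eta^{-1}P_0\eta$. Let $\mathfrak h_2$ be the Lie
algebra of the image of $H$ in $G_2$, and $\uu_2$ that of $U_2$. The
kernel of $S\to S_0$ is the unipotent group with Lie algebra
$\uu_2\cap\mathfrak q_0$, on which $\ell$ vanishes. So there is a
linear form $\ell'$ on $\text{Lie}(G_2)$ which agrees with $\ell$ on
$\uu_2$ and vanishes on $\mathfrak q_0$.

Let $Y\in\uu_2\cap\mathfrak q_0$. Then $\ell'([Y,\mathfrak q])=0$,
since $\mathfrak q_0$ is an ideal of $\mathfrak q$. Also
$\ell'([Y,\mathfrak h_2])=0$, since $\psi_H$ is a character of $H$. As
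the double coset is open,
$\mathfrak q+\mathfrak h_2=\text{Lie}(G_2)$. So $\ell'([Y,Y'])=0$ for
all $Y'$. Suppose that $Y\ne0$, and let $Y_j$ be its component of
lowest degree. By \eqref{good} there is $Y'$ of degree $2-j$ with
$\ell([Y_j,Y'])\ne0$. Then $[Y,Y']\in\uu_2$ and
$\ell'([Y,Y'])=\ell([Y_j,Y'])\ne0$, a contradiction. This proves the
first assertion.

By \eqref{dim} we now have
$\dim S_0=\dim H-\dim P\backslash G_2=\dim N=\dim S_n$. But
$\dim S_{i+1}-\dim S_i$ is the codimension of the orbit of $\xi$ in
$\Xi_i$. So all these codimensions are zero.
\end{proof}

\begin{lemma}\label{lem6}
The operator $\iota_i$ maps
$C_c^\infty(S_{i+1}\backslash\GG,\xi_{i+1})$ into
$C_c^\infty(S_i\backslash\GG,\xi_i)$.
\end{lemma}

\begin{proof}
Let $\phi$ be in the first space, and right invariant under a compact
open subgroup $K'$. Then $\iota_i\phi$ is supported on finitely many
sets $S_iV_igK'$. For $u\in V_i$ we have
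$$\iota_i\phi(ug)=\int\limits_{S_i^\xi\backslash S_i}
\xi(\sigma u\sigma^{-1})\,\phi(\sigma g)\,\xi_i(\sigma)^{-1}d\sigma .$$
The space $S_i^\xi\backslash S_i=S_{i+1}\backslash S_iV_i$ is closed in
$S_{i+1}\backslash\GG$. By Lemma \ref{lem5} it is also an open subset
of $\Xi_i$. So the right hand side is the Fourier transform of a
locally constant, compactly supported density on $\Xi_i$. It has
compact support in $u$ modulo $V_i\cap S_i$.
\end{proof}

Let $\tau_y$ be the unramified principal series of $M$ with parameter
$y$, and put $\Theta_{y,s}=Ind_P^{G_2}\tau_y\chi_s$.

\begin{proposition}\label{prop3}
Let $s$ be as in Definition \ref{def2}. For every unitary $y$, the
function $Z(t,y)=\ZZ(W_{t,y})$ of $t$ is attached to $\Theta_{y,s}$.
\end{proposition}

\begin{proof}
Let $dy$ be the Sato--Tate measure for $M$. The Casselman--Shalika
formula has two consequences. First, $|W_{t,y}|\le|W_{1,1}|$, so $Z$ is
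continuous and we may apply Fubini's theorem. Second, by orthogonality
of characters, $\delta=\iint W_{t,y}\,dt\,dy$ is supported on
$N(K_1\times K_M)$. For spherical Hecke functions $h$ on $G_1$ and $h'$
on $M$ we obtain
\begin{equation}\label{step1}
\iint\hat h(t)\hat h'(y)Z(t,y)\,dt\,dy=\ZZ(\delta*(h\otimes h')).
\end{equation}
By Lemma \ref{lem6}, the function $\iota\delta$ has compact support
modulo $S_0$. So we can write
$\iota\delta(g)=\int_{S_0}\phi(\sigma g)\xi_0(\sigma)^{-1}d\sigma$,
where $\phi=\sum_j\phi_j\otimes\phi_j'$ is in $C_c^\infty(\GG)$ and
each term is right $K_1\times K_M$ invariant. The operator $\iota$
commutes with right convolution. Since $S\cong S_0$, the integrals over
$S_0$ and $S\backslash H$ combine, and \eqref{step1} equals
\begin{equation}\label{step2}
\sum_j\int_H(\phi_j*h)(x_1)\,(\phi_j'*h')_s(\eta x_2)\,\psi_H(x)\,dx .
\end{equation}

To justify this we check that these integrals converge absolutely. The
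first factor confines the variables in $G$ and $U_1$ to compact sets.
So it is enough that $\int_{U_2}|\phi'_s(\eta ug)|\,du$ be finite for
compactly supported $\phi'$. Extend $|\phi'|$ to a nonnegative
factorizable function $f$ of compact support on $M({\bf A})$, such that
the factors of $f_{\text{Re}(s)}$ away from $v$ are positive at $\eta$.
The sum $\sum_{\gamma\in M(F)}f(\gamma m)$ is bounded in $m$. By Lemma
\ref{lem5}, the set $\eta U_2(F)$ injects into
$P_0(F)\backslash G_2(F)$. Hence
$\int_{U_2({\bf A})}f_{\text{Re}(s)}(\eta ug)\,du$ is at most a
constant times the integral, over the compact set
$U_2(F)\backslash U_2({\bf A})$, of the convergent Eisenstein series
induced from $|\chi_s|$. So it is finite, and so is its factor at $v$.

Next we smooth the second factor in \eqref{step2} on the left. Choose a
compact open subgroup $K_H\subset\ker\psi_H$ of $H$ which fixes all
$\phi_j$ on the left. Choose a compact open subgroup $K_P\subset P$
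whose image fixes all $\phi_j'$ on the left. The map
$(p,k)\mapsto p\eta k_2$ from $K_P\times K_H$ to $G_2$ is a submersion,
because the double coset is open. So it carries the Haar probability
measure to $\beta(g)dg$, with $\beta\in C_c^\infty(G_2)$. Replace $x$
by $kx$ in \eqref{step2}, and average over $K_H$. The second factor
becomes
$$b_{j,h'}(x_2)=\int_{G_2}\beta(g)\,(\phi_j'*h')_s(gx_2)\,dg .$$

Define $b_{j,y}$ by the same formula, with the zonal spherical function
$\omega_y$ in place of $h'$. Since $\phi_j'*\omega_y$ is a matrix
coefficient of $\tau_y$, and $\beta$ is smooth, $b_{j,y}$ is a matrix
coefficient of $\Theta_{y,s}$. The spherical Plancherel formula
\cite{M} reads $h'=\int\hat h'(y)\,\omega_y\,\mu(y)\,dy$, with $\mu$
continuous and positive. Hence
$b_{j,h'}=\int\hat h'(y)\,b_{j,y}\,\mu(y)\,dy$ pointwise. All these
functions are bi-invariant under one compact open subgroup. For fixed
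$h$, formula \eqref{finite} therefore involves a fixed finite set of
their values, and we may take the $y$ integral outside. We get
$$\int\hat h'(y)\left[\int\hat h(t)Z(t,y)\,dt-\mu(y)\sum_j\int_H^*
\big((\phi_j*h)\otimes b_{j,y}\big)\psi_H\right]dy=0$$ for all $h'$.
The bracket is a continuous Weyl invariant function of $y$, so it
vanishes. This is \eqref{plan}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $Q\subset P$ be the preimage of a Borel subgroup of $M$. Let $L_0$
be its Levi subgroup, and $B_0$ a Borel subgroup of $L_0$. Then
$\Theta_{y,s}$ is induced from a character of $Q$, and it embeds in the
principal series attached to
$e=y\,\chi_s\,\delta_P^{-1/2}\delta_{B_0}^{-1/2}$. Choose $(y,s)$ with
$c(y,s)\ne0$, outside countably many proper real analytic subsets. We
can arrange three things.

First, $q$ and $z_1$ are multiplicatively independent, since $a_1$ is
not constant.

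Second, $e$ has trivial stabilizer. Indeed, suppose that a Weyl element
fixes $e$ for all $(y,s)$. It fixes a strictly dominant character of
$P$, so it lies in the Weyl group of the Levi subgroup of $P$. It fixes
every $y$, so it lies in the Weyl group of $L_0$. Then it fixes
$\delta_{B_0}$, so it is trivial. By Lemma \ref{lem2} we have
$\kappa(\Theta_{y,s})=0$.

Third, $\Gamma$ is torsion free. Each of its elements has the form
$q^{n/2}f(y,s)$, where $f$ belongs to a countable set of continuous
characters of the connected group of parameters $(y,s)$. If $f$ is
nontrivial we can avoid the roots of unity. If $f$ is trivial the
element is positive.

By Proposition \ref{prop3} and Theorem \ref{th3}, Proposition
\ref{prop2} applies to the product in \eqref{euler}, with $\kappa=0$
and $d=1$. Its two conclusions are the hypotheses of Proposition
\ref{prop1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
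We may take $r_1=r_2=r_3=r$ and $z_i=y_iq^{-a(s)}$, where $y_1,y_2,y_3$
are three eigenvalues of $y$. We can choose $(y,s)$ as above so that
$q,z_1,z_2,z_3$ are multiplicatively independent. Then Proposition
\ref{prop2} applies with $d=3$ and $\kappa=0$.

Restrict all weights to the derived group. For a root $\alpha$, let
$n(\alpha)$ be the dimension of the span of the weights of $r$ which
are not orthogonal to $\alpha$. We claim that $n(\alpha)\le3$.
Otherwise there are three such weights $\mu_1,\mu_2,\mu_3$ which are
independent modulo $\alpha$. Choose rational cocharacters $x_j$ in
general position subject to $\alpha(x_j)=0$ and
$\mu_i(x_j)=\delta_{ij}$. A root which vanishes on all $x_j$ lies in
the span of $\alpha,\mu_1,\mu_2,\mu_3$, and so equals $\pm\alpha$. The
module $E$ contains a string of length at least two through each
$\mu_i$. These strings span a submodule of dimension at least $6$, on
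which the Borel subgroup of $L$ acts through a group of dimension $5$.
This contradicts sphericity, and the claim follows.

By Theorem \ref{th1}, it remains to find $\alpha$ with $n(\alpha)\ge4$
for each entry of the tables of rank at least four, other than $SL_n$,
$Sp_{2n}$ and $SO_n$. For a tensor product with factors of ranks
$k'\ge k''$, take $\alpha=e_1-e_2$ in the second factor. Then
$n(\alpha)\ge k'+\min(2,k'')\ge4$. For
$$S^2SL_n,\ \ \Lambda^2SL_n\ \ (n\ge5),\quad\Ad SL_5,\quad
\Lambda^2_0Sp_{2n},\quad\Lambda^3SL_6,\quad Spin_{10},\quad Spin_{12}$$
the root $e_1-e_2$ gives $n(\alpha)=n-1,\ n-1,\ 4,\ n,\ 4,\ 4,\ 5$
respectively. For $Spin_9$ and $Spin_{11}$ take a short root, to which
no weight is orthogonal. For $F_4$, $E_6$ and $E_7$ take a long root.
The weights with $\langle\mu,\alpha^\vee\rangle=1$ form the defining
representation of $Sp_6$, $SL_6$ and $SO_{12}$ respectively, and
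$n(\alpha)$ is the full rank.
\end{proof}

\section{\bf Proof of Lemma \ref{lem4}}

Choose over $F$ a $T$ stable Lagrangian $\mathfrak l'$ with
$\g(1)=\mathfrak l\oplus\mathfrak l'$. A subscript $\mathfrak o$
denotes integral points. Since we exclude finitely many places, we may
assume the following. The place $v$ is odd and unramified, and $\psi$
has conductor $\mathfrak o$. The lattice $\g_{\mathfrak o}$ splits
according to the grading, the weights of $T$, and
$\mathfrak l\oplus\mathfrak l'$. The form $\ell$ is integral, and
\eqref{good} holds modulo $\varpi$. Put
$$\jj_n=\varpi^{-n}\mathfrak l_{\mathfrak o}\ \oplus\
\varpi^{n}\mathfrak l'_{\mathfrak o}\ \oplus\
\bigoplus_{j\ne1}\varpi^{4n(1-j)}\g(j)_{\mathfrak o}.$$ Conjugation by
the grading cocharacter at $\varpi^{4n}$ carries $\jj_n$ to a lattice
between $\varpi^{5n}\g_{\mathfrak o}$ and
$\varpi^{3n}\g_{\mathfrak o}$. Hence
$[\jj_n,\jj_n]\subset\varpi^n\jj_n$. The exponents on $\g(j)$ and
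$\g(2-j)$ are opposite, as are those on $\mathfrak l$ and
$\mathfrak l'$. Hence $\ell([\jj_n,\jj_n])\subset\mathfrak o$, and by
\eqref{good}
\begin{equation}\label{dual}
\text{if $X\in\uu$ and $\ell([X,\jj_n])\subset\mathfrak o$, then
$X\in\jj_n$.}
\end{equation}

Let $n$ be large. By the Campbell--Hausdorff formula, $J_n=\exp\jj_n$
is a group and $\theta_n(\exp X)=\psi(\ell(X))$ is a character of it.
Put $U(n)=\exp(\jj_n\cap\uu)$. These groups increase to $U$. The same
formula shows that any splitting of $\jj_n$, or of $\jj_n\cap\uu$, into
two summands gives a product decomposition of the corresponding group,
in either order, compatible with measures.

Let $\Phi$ be bi-$K_0$-invariant, and let $\Phi_n(x)$ be the average of
$\Phi(uxu')\psi_H(uu')$ over $U(n)\times U(n)$. The complement of
$\jj_n\cap\uu$ formed by $\mathfrak l'$ and the degrees $j\le0$ lies in
$\varpi^n\g_{\mathfrak o}\cap\ker\ell$. For $n$ large its exponential
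lies in $K_0$. So $\Phi_n$ is also the average over $J_n\times J_n$
against $\theta_n$, and
\begin{equation}\label{equiv}
\Phi_n(kxk')=\theta_n(kk')^{-1}\Phi_n(x),\qquad k,k'\in J_n .
\end{equation}
We have $\jj_{n+1}\subset\varpi^{-C}\jj_n$ with $C$ independent of $n$.
So for $n$ large, $U(n+1)$ normalizes $J_n$. Moreover, for
$X\in\jj_{n+1}\cap\uu$ and $Y\in\jj_n$, the terms of $\Ad(e^X)Y$ of
order at least two in $X$ lie in $[\jj_n,\jj_n]$. Thus
\begin{equation}\label{conj}
\theta_n(e^Xe^Ye^{-X})=\psi\big(\ell(Y)+\ell([X,Y])\big).
\end{equation}
None of the conditions on $n$ so far involves $a$.

Fix $a\in T$. Let $\g^+$ be the sum of the weight spaces with
$|\beta(a)|\le1$, and $\g^-$ the sum of the others. Put
$U^\pm(n)=\exp(\jj_n\cap\uu\cap\g^\pm)$. Then
$aU^+(n)a^{-1}\subset U^+(n)$ and $a^{-1}U^-(n)a\subset U^-(n)$. It
follows that
$$U(n)aU(n)=U^+(n)\,a\,U^-(n),\qquad
\vol\big(U(n)aU(n)a^{-1}\big)=d(a)\vol U(n).$$

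We claim that $\Phi_n$ vanishes on $U(n+1)aU(n+1)$ outside
$U(n)aU(n)$. Write such a point as $x=e^{X^+}a\,e^{X^-}$, where
$X^\pm\in\jj_{n+1}\cap\uu\cap\g^\pm$ are not both in $\jj_n$. Suppose
that $Y$ and $Y'=\Ad(a^{-1})Y$ both lie in $\jj_n$. Put
$k=e^{X^+}e^Ye^{-X^+}$ and $k'=e^{-X^-}e^{Y'}e^{X^-}$. These elements
lie in $J_n$, and $kx=xk'$. Also $\ell(Y)=\ell(Y')$. By \eqref{equiv}
and \eqref{conj}, we get $\Phi_n(x)=0$ as soon as
\begin{equation}\label{ne}
\psi\big(\ell([X^+,Y])+\ell([X^-,Y'])\big)\ne1 .
\end{equation}
Recall that $\ell$ vanishes on the nontrivial weight spaces of $T$.

Suppose first that $X^+\notin\jj_n$. By \eqref{dual} there is a weight
vector $Y\in\jj_n$ with $\psi(\ell([X^+,Y]))\ne1$. Its weight satisfies
$|\beta(a)|\ge1$. Hence $Y'\in\jj_n$. Also $[X^-,Y']\in\g^-$, on which
$\ell$ vanishes. So \eqref{ne} holds.

Suppose next that $X^+\in\jj_n$. By \eqref{equiv} we may assume that
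$X^+=0$. Then $X^-\notin\jj_n$, and there is a weight vector
$Y'\in\jj_n$ with $\psi(\ell([X^-,Y']))\ne1$. Its weight satisfies
$|\beta(a)|<1$, so $Y=\Ad(a)Y'$ lies in $\jj_n$. Again \eqref{ne}
holds, and the claim is proved.

Let $I_m$ denote the left hand side in Lemma \ref{lem4}. For $m=n$ and
$m=n+1$ the set $U(m)aU(m)$ is bi-invariant under $U(n)$, so $I_m$ is
unchanged when $\Phi$ is replaced by $\Phi_n$. The claim then gives
$I_{n+1}=I_n$. This holds for all large $n$, uniformly in $a$ and
$\Phi$. Finally, $\Phi_n(ua)\psi_H(u)=\Phi_n(a)$ for
$u\in U(n)aU(n)a^{-1}$. Therefore
$I_n=d(a)\vol(U(n))\,\Phi_n(a)$, which is the right hand side. \qed

\end{document}
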